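# Linear Programming Decoding and the Gap to Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that linear programming (LP) decoding cannot achieve the capacity of the binary symmetric channel or of the binary-input Gaussian channel, whatever the binary linear code and whatever its parity-check matrix. The same holds for every factor graph with hidden variables and linear constraints of bounded size, and for every fixed level of the Sherali–Adams hierarchy. Under all these decoders, a capacity-achieving sequence of codes has threshold zero. Feldman and Stein reached capacity with a different LP, whose local codes grow as the gap $\varepsilon$ shrinks. We show that on the binary symmetric channel, for bounded bit degree, the least possible redundancy of such local codes is $\varepsilon^{-\Theta(1)}$.

**Index terms** — Linear programming decoding, pseudo-codewords, canonical completion, channel capacity, redundant parity checks, Tanner codes.

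## 1 Introduction

Two questions motivate this paper. The first is whether the LP decoder of Feldman, Wainwright, and Karger [2] can achieve capacity. It does so on the erasure channel, where it matches the peeling decoder [2], [3]. For other channels one may hope to succeed by choosing the code well, or by tightening the relaxation with redundant checks or lift-and-project steps, as proposed in [2]. The second question comes from Feldman and Stein [4], who reached capacity on the binary symmetric channel (BSC) by replacing parity checks with large local codes. How large must these codes be?

The negative results we know concern restricted families.

- Vontobel and Koetter [5] bound the LP threshold in terms of the row weight. Together with Gallager's bound [6], this rules out regular parity-check matrices.
- Bazzi, Ghazi, and Urbanke [7] treat spatially coupled ensembles.
- Bazzi and Audah [8] show that redundant checks do not help under certain conditions on the Tanner graph.
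- Ghazi and Lee [9] prove hierarchy lower bounds for random regular low-density parity-check (LDPC) codes.

We answer the first question negatively with no structural assumption on the code, and we answer the second up to the degree of a polynomial.

Our starting point is an idea of Smarandache and Vontobel [1]. To show that LP decoding of the $\mathrm{PG}(2,q)$-based code fails beyond $q$ bit flips, they build a pseudo-codeword from the received word: it equals $1$ on the flipped bits and $1/q$ elsewhere. This generalizes the canonical completion of [10], and a similar vector appears in [5]. We show that such two-valued vectors are feasible for much stronger relaxations, once they are modified on a set of exceptional coordinates. An entropy argument then shows that a code close to capacity has few exceptional coordinates.

Sec. 2 fixes the setup and Sec. 3 gives the entropy argument. Secs. 4, 5, and 6 treat parity-check matrices, relaxations with hidden variables, and Tanner codes, respectively. Sec. 7 concludes, and the appendix holds the two longer proofs.

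Throughout, $|h|$ is the Hamming weight of $h$, $h_2$ is the binary entropy function, and $x^+$ and $x^-$ are the positive and negative parts of $x$. Entropies are measured in bits.

## 2 Channels and LP Decoding

Let $\mathcal C$ be a binary linear code of length $n$, dimension $k$, and rate $R=k/n$. In the converse results we assume that no coordinate of $\mathcal C$ is identically zero. Deleting such a coordinate only raises the rate.

Let $W$ be a binary-input memoryless symmetric (BMS) channel of capacity $\operatorname{cap}(W)>0$. Let $\Lambda$ be the log-likelihood ratio of its output when $0$ is sent.

**Definition 1.** The channel $W$ is *admissible* if $0<\mathbb E|\Lambda|<\infty$. In this case we put $\kappa=\mathbb E|\Lambda|/\mathbb E\Lambda^-$.

Channel symmetry gives $0<\mathbb E\Lambda^-<\mathbb E\Lambda^+$, so $2<\kappa<\infty$. The Gaussian channel is admissible. So is the BSC with cross-over probability $0<p<1/2$, for which $\kappa=1/p$. The erasure channel is not.

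Given a relaxation $\mathcal Q\supseteq\mathcal C$ and the vector $\lambda$ of log-likelihood ratios, the LP decoder outputs a point $\omega\in\mathcal Q$ of least cost $\langle\omega,\lambda\rangle$. We write $P_e$ for the probability that this point differs from the transmitted codeword, which is uniformly distributed.

Each relaxation below contains a set that is invariant under the reflections $\omega\mapsto(|\omega_i-x_i|)_i$, $x\in\mathcal C$. By channel symmetry, $P_e$ is at least the probability that this set contains a point of negative cost when $0$ is sent. We therefore construct all pseudo-codewords assuming that $0$ was sent.

The standard relaxation is the fundamental polytope $\mathcal P(\mathbf H)$ of a parity-check matrix $\mathbf H$. It is the intersection of the convex hulls of the single parity-check codes defined by the rows. Its conic hull $\mathcal K(\mathbf H)$ consists of the vectors $\omega\ge0$ such that

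$$\omega_i\le\sum_{i'\in\operatorname{supp}(h)\setminus\{i\}}\omega_{i'}\quad\text{for every row } h \text{ and every } i\in\operatorname{supp}(h).\tag{1}$$

Every vector of $\mathcal K(\mathbf H)$ has a positive multiple in $\mathcal P(\mathbf H)$ [2], [10].

## 3 Locality and the Gap to Capacity

**Definition 2.** The *locality* $\ell_i\in\{2,3,\dots,\infty\}$ of a coordinate $i$ is the least weight of a word of $\mathcal C^\perp$ whose support contains $i$. We put $B_w=\{i:\ell_i\le w\}$.

Every dual word of weight at most $w$ is thus supported in $B_w$. For real $x\ge1$ let

$$\varphi(x)=\frac1{\ln2}\sum_{j\ge1}\frac{\big(\mathbb E\tanh^{2j}(\Lambda/2)\big)^x}{2j(2j-1)},\qquad\psi(x)=\frac{\varphi(x)}x .$$

The function $\psi$ is positive, decreasing, and convex, and it tends to $\psi(\infty)=0$. For the BSC, $\varphi(x)=1-h_2\big(\tfrac12(1-(1-2p)^x)\big)$.

The next lemma is Gallager's argument [6], in the form given for BMS channels by Wiechman and Sason [11], applied to a greedily chosen set of checks.

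**Lemma 3.** *Let $X$ be a uniform codeword and let $Y$ be the output of a BMS channel $W$. If some decoder has block error probability $P_e$, then*

$$\sum_{i=1}^n\psi(\ell_i)\ \le\ n\operatorname{cap}(W)-I(X;Y)\ \le\ n\operatorname{cap}(W)-(1-P_e)k+1 .$$

*Proof:* The second inequality is Fano's. For the first, visit the coordinates of finite locality in order of non-decreasing $\ell_i$. Whenever $i$ is not yet covered, select a dual word of weight $\ell_i$ through $i$. The selected words $g_1,\dots,g_m$ are linearly independent, since each covers a new coordinate. Every visited $i$ lies in some $g_j$ with $|g_j|\le\ell_i$. Hence

$$\sum_i\psi(\ell_i)\le\sum_j|g_j|\,\psi(|g_j|)=\sum_j\varphi(|g_j|).$$

The output is equivalent to a pair $(A,S)$, where $A_i=|\lambda_i|$ and $S=X+N$ is the vector of hard decisions. Here $(A,N)$ is independent of $X$. Given $A$, the $N_i$ are independent with $\mathbb E[(-1)^{N_i}\mid A]=\tanh(A_i/2)$. It follows that $n\operatorname{cap}(W)-I(X;Y)=n-H(S\mid A)$.

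Complete the $g_j$ to a basis of $\mathbb F_2^n$. Since $g_j\cdot S=g_j\cdot N$,

$$n-H(S\mid A)\ge\sum_j\big(1-H(g_j\cdot N\mid A)\big).$$

The $j$-th term equals $\varphi(|g_j|)$, by the expansion $1-h_2(\frac{1-b}2)=\frac1{\ln2}\sum_{l\ge1}\frac{b^{2l}}{2l(2l-1)}$. ∎

## 4 Arbitrary Parity-Check Matrices

**Theorem 4.** *Let $W$ be admissible. Consider any sequence of binary linear codes of growing length, with arbitrary parity-check matrices $\mathbf H$. If LP decoding over $\mathcal P(\mathbf H)$ has $P_e\to0$, then*

$$\limsup R\le\operatorname{cap}(W)-\psi(\kappa).$$

*Proof:* Fix an integer $M\ge2$ and let $m_i=\min(\ell_i,M)$. Put

$$\omega_i=\begin{cases}m_i-1&\text{if }\lambda_i<0,\\ 1&\text{otherwise.}\end{cases}$$

All entries are at least $1$, and a row through $i$ contains at least $\ell_i-1$ other coordinates. So (1) holds for every $\mathbf H$.

The cost of $\omega$ is a sum of independent terms with means

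$$\mathbb E\Lambda^+-(m_i-1)\,\mathbb E\Lambda^-=(\kappa-m_i)\,\mathbb E\Lambda^- .$$

These terms follow at most $M$ distinct integrable laws, so the weak law of large numbers applies. Therefore $P_e\to0$ forces $\limsup\frac1n\sum_im_i\le\kappa$.

Since $\psi(\ell_i)\ge\psi(m_i)-\psi(M)$, Jensen's inequality gives $\liminf\frac1n\sum_i\psi(\ell_i)\ge\psi(\kappa)-\psi(M)$. Apply Lemma 3 and let $M\to\infty$. ∎

**Example 5.** On the BSC, the rate under LP decoding is asymptotically at most

$$1-h_2(p)-p\left(1-h_2\!\left(\frac{1-(1-2p)^{1/p}}2\right)\right),$$

even if every dual codeword is used as a check. For small $p$ the loss is about $0.013\,p$.

**Remark 6.** For the $\mathrm{PG}(2,q)$-based code all localities equal $q+1$, and $\omega$ is a multiple of the pseudo-codeword in [1]. Bounds on pseudo-weights in terms of the dual distance appear in [12]. The individual localities are needed here because a code close to capacity may still have a few light checks.

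## 5 Hidden Variables and Stronger Relaxations

We now define a single polytope that lies inside all relaxations of a given local complexity. Let $\mathcal C^*=\mathbb F_2^n/\mathcal C^\perp$ be the space of linear functionals on $\mathcal C$, and let $x_i\in\mathcal C^*$ be the $i$-th coordinate.

**Definition 7.** Let $s\ge2$. A function $f:\mathcal C^*\to\mathbb R$ with $f(0)=1$ is *$s$-consistent* if

$$\mu_U(\alpha):=2^{-\dim U}\sum_{u\in U}(-1)^{\alpha(u)}f(u)\ge0$$

for every subspace $U$ of dimension at most $s$ and every linear map $\alpha:U\to\mathbb F_2$. The polytope $\mathcal P_s(\mathcal C)$ consists of the points $\big(\tfrac12(1-f(x_i))\big)_i$ with $f$ $s$-consistent.

The $\mu_U$ are probability distributions, and they agree under restriction to subspaces. The polytope $\mathcal P_s(\mathcal C)$ is invariant under reflections by codewords. It is contained in each of the following relaxations.

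1. *Every fundamental polytope.* Let $u_j$ be the sum of the first $j$ coordinates of a check, and let $x_i$ be its next coordinate. The distributions on the subspaces $\langle u_j,x_i\rangle$ glue into a Markov chain whose trajectories satisfy the check.

2. *The LP of any factor graph with binary visible and hidden variables, whose constraints are linear and have at most $2^s$ valid configurations each.* Choose a linear map sending each codeword to a valid configuration of the whole graph above it. Every variable then becomes a functional on $\mathcal C$. The variables of one constraint span a subspace $U$ with $\dim U\le s$, and $\mu_U$ serves as their local distribution. Parity checks of any degree may be added, as in item 1. This covers the trellis-based LPs for turbo-like codes and the LP for polar codes studied in [13].

3. *Level $s-2$ of the Sherali–Adams hierarchy over any $\mathcal P(\mathbf H)$.* Conditioning on the values of at most $s-2$ coordinates leaves a $2$-consistent function. By item 1 it gives a point of $\mathcal P(\mathbf H)$.

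The next lemma extends two-valued vectors to $s$-consistent functions. Defining moments through short parities goes back to Grigoriev [14] and Schoenebeck [15]. Here the moments are biased, and they must be consistent on all functionals.

**Lemma 8.** *Let $0<a<1/2$, let $r$ be an integer with $(1-2a)^r\le a^s$, and let $w=(s+1)r$. If $\omega_i=1/2$ for $i\in B_w$ and $\omega_i\in[a,1-a]$ for all other $i$, then $\omega\in\mathcal P_s(\mathcal C)$.*

*Proof:* For $h\in\mathbb F_2^n$ put $b^h=\prod_{i\in\operatorname{supp}(h)}(1-2\omega_i)$. Call $h$ *short* if $|h|\le r$ and its support avoids $B_w$. We use repeatedly that a dual word of weight at most $w$ avoiding $B_w$ is zero. In particular, a class $u\in\mathcal C^*$ has at most one short representative. Define

$$f(u)=\begin{cases}b^h&\text{if $u$ has the short representative $h$,}\\0&\text{if $u$ has none.}\end{cases}$$

Then $f(0)=1$, and $f(x_i)=1-2\omega_i$ for $i\notin B_w$.

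Suppose that $i\in B_w$ and that $x_i$ has a short representative $h$. The sum of $h$ and the $i$-th unit vector is a dual word of weight at most $w$, so it is supported in $B_w$. This forces $h=0$, and then coordinate $i$ is identically zero, which was excluded. Hence $f(x_i)=0=1-2\omega_i$.

Now fix $U$ with $\dim U\le s$. Among the classes in $U$ that have short representatives, choose a basis of their span. Let $V\subseteq\mathbb F_2^n$ be spanned by the short representatives of this basis, and put $m=\dim V\le s$. The space $V$ maps injectively into $U$. Its words avoid $B_w$ and have weight at most $sr$.

If a short word $h$ represents a class in $U$, then some $h'\in V$ represents the same class. The dual word $h+h'$ avoids $B_w$ and has weight at most $w$, so $h=h'$. Consequently,

$$\sum_{u\in U}(-1)^{\alpha(u)}f(u)=\sum_{h\in V}(-1)^{\alpha(h)}b^h-\sum_{h\in V,\ |h|>r}(-1)^{\alpha(h)}b^h .\tag{2}$$

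Let $Z$ have independent bits with means $\omega_i$. The first sum on the right equals

$$2^m\Pr[\,h\cdot Z=\alpha(h)\text{ for all }h\in V\,].$$

These are $m$ independent equations. Whatever the other bits are, they can be solved for a fixed set of $m$ bits, so the probability is at least $a^m$. The second sum has absolute value at most $2^m(1-2a)^r\le2^ma^m$. Thus (2) is non-negative. ∎

**Theorem 9.** *Let $W$ be admissible, let $s\ge2$, and put $w=(s+1)\lceil s\kappa\ln(2\kappa)\rceil$. Consider any sequence of binary linear codes of growing length, decoded over relaxations $\mathcal Q\supseteq\mathcal P_s(\mathcal C)$.*

1. *If $|B_w|\le n/(2\kappa)$ along the sequence, then $P_e\to1$.*
2. *If $P_e\to0$, then $\limsup R\le\operatorname{cap}(W)-\psi(w)/(2\kappa)$.*

*Proof:* Let $a=1/(2\kappa)$ and $r=\lceil s\kappa\ln(2\kappa)\rceil$, so that $(1-2a)^r\le e^{-r/\kappa}\le a^s$. Put $\omega_i=1/2$ on $B_w$. Elsewhere put $\omega_i=1-a$ if $\lambda_i<0$, and $\omega_i=a$ otherwise. By Lemma 8, $\omega\in\mathcal P_s(\mathcal C)$.

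A coordinate outside $B_w$ has mean cost $a\,\mathbb E|\Lambda|-\mathbb E\Lambda^-=-\tfrac12\mathbb E\Lambda^-$. A coordinate in $B_w$ has mean cost at most $\tfrac12\kappa\,\mathbb E\Lambda^-$. If $|B_w|\le n/(2\kappa)$, which is less than $n/4$, the total mean is at most $-\tfrac n8\mathbb E\Lambda^-$. The weak law of large numbers gives part 1.

If $P_e\to0$, it follows that $|B_w|>n/(2\kappa)$ for large $n$. Since $\sum_i\psi(\ell_i)\ge|B_w|\psi(w)$, Lemma 3 gives part 2. ∎

For a fixed channel, the gap in Theorem 9 is $e^{-O(s^2)}$. Codes that do achieve capacity fail at every noise level.

**Corollary 10.** *Suppose that a sequence of binary linear codes achieves the capacity of some BMS channel $W_0$ with $\operatorname{cap}(W_0)>0$, with vanishing block error probability under some decoder. Then, for every fixed $s$ and every admissible channel, LP decoding over any $\mathcal Q\supseteq\mathcal P_s(\mathcal C)$ has $P_e\to1$.*

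*Proof:* Lemma 3 applied to $W_0$ gives $|B_w|=o(n)$ for every fixed $w$. Now use part 1 of Theorem 9. ∎

**Example 11.** Capacity-achieving polar codes for the erasure channel retain that property under LP decoding on their sparse factor graph [13]. By Corollary 10, the same decoder fails on the BSC for every $p>0$. Adding redundant checks or hidden variables, with linear constraints of bounded size, does not change this.

## 6 Tanner Codes with Large Local Codes

We turn to the LP of Feldman and Stein [4]. In their setting the gap of Theorem 9 can be improved to a polynomial one. In this section the channel is a BSC with fixed $0<p<1/2$.

**Definition 12.** An *$(s,\Delta)$-Tanner relaxation* of $\mathcal C$ is a polytope

$$\{\omega\in\mathcal P(\mathbf H):\ \omega|_{I_j}\in\operatorname{conv}(\mathcal C_j)\text{ for all }j\}.$$

Here $\mathbf H$ is any parity-check matrix of $\mathcal C$. Each $\mathcal C_j$ is a linear code on a coordinate set $I_j$ that contains $\mathcal C|_{I_j}$ and has redundancy at most $s$. Each coordinate lies in at most $\Delta$ of the sets $I_j$.

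Neither the lengths of the local codes nor the number of rows of $\mathbf H$ is restricted.

**Theorem 13.** *There is a constant $c=c(p)>0$ such that the following holds for all $s,\Delta\ge1$. If LP decoding of a sequence of codes of growing length over $(s,\Delta)$-Tanner relaxations has $P_e\to0$, then*

$$\limsup R\le1-h_2(p)-\frac c{s^{19}\Delta^3}.$$

*Proof:* See Sec. A.1. ∎

The following quantitative form of the construction in [4] shows that polynomial growth also suffices.

**Proposition 14.** *For every sufficiently small $\varepsilon>0$ there is a sequence of codes of rate at least $1-h_2(p)-\varepsilon$ with $(s,2)$-Tanner relaxations, where $s=O(\varepsilon^{-2}\log(1/\varepsilon))$, such that $P_e\to0$.*

*Proof:* See Sec. A.2. ∎

Thus, for fixed $\Delta\ge2$, the least local redundancy that allows a gap $\varepsilon$ is $\varepsilon^{-\Theta(1)}$.

## 7 Conclusions

On an admissible channel, no binary linear code approaches capacity under an LP decoder built from parity checks or from linear constraints of bounded size. The obstruction is a pseudo-codeword read off from the received word, as in [1]. For Tanner relaxations on the BSC, the polynomial growth of the local codes is unavoidable.

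We have not determined the exponent in Theorem 13, nor whether a polynomial bound holds for $\mathcal P_s(\mathcal C)$. Our results concern the usual cost function and say nothing about decoders that weight different positions differently.

## Appendix A: Proofs

### A.1 Proof of Theorem 13

Scale the costs so that $\lambda_i=(-1)^{N_i}$, where $N$ is the channel noise. Put

$$a=\frac p2,\quad w=\Big\lceil\frac{s+\ln(8/a)}a\Big\rceil,\quad t=sw,\quad\delta=\frac p{6\sqrt t},\quad\eta=\frac p{96\,t\Delta}.$$

Then $2^s(1-a)^w\le a/8$ and $t=O(s^2)$. Implied constants depend only on $p$.

**Step 1: reduction to short local codes.** We first claim the following. If a linear code has redundancy $\rho\le s$ and no non-zero dual word of weight at most $w$, then the convex hull of each of its cosets contains the box $[a,1-a]^{\text{length}}$.

Fix $\omega$ in the box and a real vector $\mu$. Let $Z$ have independent bits with means $q_i=\omega_i-\frac a2\operatorname{sgn}\mu_i$, so that $|1-2q_i|\le1-a$. By Fourier inversion, the probability that $Z$ lies in the coset is $2^{-\rho}(1+\theta)$ with $|\theta|\le a/8$. The same estimate holds conditionally on $Z_i=1$. Hence the mean $m$ of $Z$ conditioned on the coset satisfies $|m_i-q_i|\le a/2$, and so $\langle\mu,m\rangle\le\langle\mu,\omega\rangle$. Since $\mu$ was arbitrary, no hyperplane separates $\omega$ from the hull. This proves the claim.

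For each local code, construct a *core* $J_j\subseteq I_j$ as follows. Start with the empty set. While some $h\in\mathcal C_j^\perp$ has between $1$ and $w$ non-zero entries outside $J_j$, add its support to $J_j$. Each step increases the dimension of the space of dual words supported in $J_j$, so $|J_j|\le t$.

Let $\mathcal C_j'=\mathcal C_j|_{J_j}$. The completions of a word of $\mathcal C_j'$ to a word of $\mathcal C_j$ form a coset of a code on $I_j\setminus J_j$ to which the claim applies. Therefore, for $\omega\in[a,1-a]^n$,

$$\omega|_{J_j}\in\operatorname{conv}(\mathcal C_j')\ \Longrightarrow\ \omega|_{I_j}\in\operatorname{conv}(\mathcal C_j).\tag{3}$$

**Step 2: a core with a nearly uniform syndrome.** Let $\sigma$ be a surjective syndrome map of $\mathcal C_j'$. Let $\tau_j$ be the $\ell_1$-distance between the law of $\sigma(N|_{J_j})$ and the uniform law $\mathsf U$.

Fix any coordinate set $B$. Let $q_i=q_i'=1/2$ on $B$, and let $q_i=p$ and $q_i'=p-\delta$ elsewhere. Let $Z$ have independent bits with means $q_i$. In this step all vectors are restricted to $J_j$. We claim that

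$$\Pr\big[\,q'\notin\operatorname{conv}(Z+\mathcal C_j')\,\big]\le Kt^3\tau_j\tag{4}$$

for a constant $K=K(p)$.

Consider a coset whose hull misses $q'$. There is a unit vector $\mu$ such that $\langle\mu,z-q'\rangle>0$ on this coset. Then $F(z)=\langle\mu,z-q\rangle$ exceeds $-\delta\sqrt t=-p/6$ there, so the cubic

$$G=(F+p/6)(F-1)^2$$

is non-negative on the coset.

Keep $\mu$ fixed and take expectations over $Z$. We have $\mathbb EF=0$, $v:=\mathbb EF^2\in[p/2,1/4]$, and $\mathbb EF^3\le v$. Hence

$$\mathbb EG\le-v+\tfrac p6(1+v)\le-p/4 .$$

By Hoeffding's inequality, $(\mathbb EG^2)^{1/2}$ is at most an absolute constant $K_0$. Expand $G$ in the orthonormal functions

$$\chi_S=\prod_{i\in S}\frac{Z_i-q_i}{\sqrt{q_i(1-q_i)}},\qquad|S|\le3 .$$

All coefficients have absolute value at most $K_0$, and the conditional mean of $G$ on the coset is non-negative. So on this coset

$$\sum_{1\le|S|\le3}\big|\mathbb E[\chi_S\mid\sigma(Z)]\big|\ge\frac p{4K_0}.\tag{5}$$

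It remains to bound the mean of each term. Let $P_S$ be the law of the syndrome of $Z$ with the bits in $S$ set to zero. Since $\mathbb E\chi_S=0$ and $\mathbb E|\chi_S|\le1$, conditioning on the bits in $S$ gives

$$\mathbb E\big|\mathbb E[\chi_S\mid\sigma(Z)]\big|\le\|P_S-\mathsf U\|_1 .$$

Add noise of mean $p$ to the bits in $S$, one at a time. Each addition replaces a function $g$ by $(1-p)g+pg'$, where $g'$ is a translate of $g$. It therefore shrinks $\ell_1$-norms by a factor of no less than $1-2p$. The resulting law is a convolution of the law of $\sigma(N)$ with another distribution, so it lies within $\tau_j$ of $\mathsf U$. Thus $\|P_S-\mathsf U\|_1\le(1-2p)^{-3}\tau_j$.

The sum in (5) has at most $t^3$ terms, so Markov's inequality yields (4).

**Step 3: the exceptional set.** Let $X$ be a uniform codeword and $Y=X+N$. Define $\varepsilon_n$ by

$$n\varepsilon_n=n-H(Y)=n(1-h_2(p))-I(X;Y).$$

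Pinsker's inequality and data processing give $\tau_j^2\le2\big(|J_j|-H(Y|_{J_j})\big)$. Shearer's inequality [16] says that $\sum_JH(Y|_J)\ge\Delta H(Y)$ for any family of sets covering each coordinate $\Delta$ times. Padding the cores with singletons, we obtain

$$\sum_j\tau_j^2\le2\Delta n\varepsilon_n .$$

Call a core *heavy* if $\tau_j>\tau:=\eta/(Kt^3)$. Let $w_0=\lceil2/p\rceil$, and let $B$ be the union of $B_{w_0}$ and the heavy cores. This set does not depend on the noise. By the last display and Lemma 3,

$$|B|\le n\varepsilon_n\Big(\frac{2t\Delta}{\tau^2}+\frac1{\psi(w_0)}\Big)=O(t^9\Delta^3)\,n\varepsilon_n .\tag{6}$$

**Step 4: the pseudo-codeword.** Let $Z$ agree with $N$ outside $B$ and consist of fresh uniform bits on $B$. For each non-empty core that is not heavy, the event in (4) has probability at most $\eta$. It shares variables with at most $t\Delta$ other such events.

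We use the theorem of Moser and Tardos [17]. Suppose that each of finitely many events, determined by independent variables, has probability at most $x(1-x)^d$ and shares variables with at most $d$ others. Start from a random sample, and repeatedly resample the variables of an event that occurs. Then the process ends in an assignment avoiding all events, and each event is resampled at most $x/(1-x)$ times in expectation.

The hypothesis holds with $x=2\eta$ and $d=t\Delta$. Starting from $Z$, we obtain a vector $\tilde Z$ avoiding all our events. It differs from $Z$ in at most $4\eta\Delta n\le\delta n/4$ places in expectation. Put

$$\omega_i=\begin{cases}1/2&\text{if }i\in B,\\ p-\delta&\text{if }i\notin B\text{ and }\tilde Z_i=0,\\ 1-p+\delta&\text{if }i\notin B\text{ and }\tilde Z_i=1.\end{cases}$$

All entries lie in $[a,1-a]$. We check that a positive multiple of $\omega$ is feasible.

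- On a heavy core, $\omega$ is constantly $1/2$, which is the mean of a uniform word of $\mathcal C_j'$.
- On any other core, $q'\in\operatorname{conv}(\tilde Z+\mathcal C_j')$. Reflecting by $\tilde Z$ gives $\omega|_{J_j}\in\operatorname{conv}(\mathcal C_j')$.
- By (3), all local constraints therefore hold. They continue to hold when $\omega$ is scaled down.
- A row of $\mathbf H$ of weight at most $w_0$ lies inside $B$ and has weight at least $2$, so it satisfies (1). A heavier row satisfies (1) because $w_0a\ge1$.

If $\tilde Z$ were equal to $Z$, each coordinate outside $B$ would have mean cost

$$(1-p)(p-\delta)-p(1-p+\delta)=-\delta .$$

Each coordinate of $B$ has mean cost at most $1/2$, and each changed bit alters the cost by at most $1$. Hence

$$\mathbb E\langle\omega,\lambda\rangle\le-\delta n+|B|+\delta n/4 .$$

If $|B|\le\delta n/4$, this is at most $-\delta n/2$. As the cost is never below $-n$, it is then negative with probability at least $\delta/2$, so $P_e\ge\delta/2$.

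Thus $P_e\to0$ forces $|B|>\delta n/4$ for large $n$. By (6),

$$\varepsilon_n=\Omega(t^{-19/2}\Delta^{-3})=\Omega(s^{-19}\Delta^{-3}).$$

The second inequality of Lemma 3 completes the proof. ∎

### A.2 Proof of Proposition 14

Let $\xi>0$ be small, and let $t=\lceil K\xi^{-2}\ln(1/\xi)\rceil$ for a large constant $K=K(p)$. We choose two codes of length $t$.

For the first, take a random parity-check matrix with $\lceil t\,h_2(p+3\xi)\rceil$ rows. The expected number of non-zero codewords within distance $(p+2\xi)t$ of any fixed vector is $2^{-\Omega(\xi t)}$. Call a noise vector *good* if it has weight at most $(p+\xi)t$ and has no non-zero codeword within distance $(p+2\xi)t$. By Hoeffding's and Markov's inequalities, some such code $\mathcal C_1$ has minimum distance at least $pt$ and good noise with probability at least $1-\xi^5$. For good noise $N$, every $c\in\mathcal C_1$ satisfies

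$$\langle c,\lambda\rangle=|c+N|-|N|\ge\xi|c|.\tag{7}$$

For the second, let $\mathcal C_2$ be a Gilbert–Varshamov code of minimum distance at least $\xi^2t$ and redundancy $O(\xi t)$.

By [18], there are arbitrarily large $t$-regular bipartite graphs whose biadjacency matrix $A$ has second singular value at most $2\sqrt t$. Take one with $M$ vertices on each side. Place the bits on its edges, and impose $\mathcal C_1$ at the left vertices and $\mathcal C_2$ at the right vertices. The resulting code has rate at least $1-h_2(p)-O(\xi)$, and we have $s\le t$ and $\Delta=2$.

Let $\omega\ne0$ be feasible. Let $x_u$ and $y_v$ be the sums of $\omega$ at a left vertex $u$ and a right vertex $v$. The minimum distances give $\omega_{uv}\le x_u/(pt)$ and $\omega_{uv}\le y_v/(\xi^2t)$. Summing over edges, we get

$$A^{\mathsf T}x\ge pt\,y,\qquad Ay\ge\xi^2t\,x .$$

We now argue as in Tanner's eigenvalue bound [19]:

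$$p\xi^2t^2\|x\|_2^2\le\|A^{\mathsf T}x\|_2^2\le\frac{t^2}M\|x\|_1^2+4t\|x\|_2^2 .$$

Since $p\xi^2t\ge8$, this yields $\|x\|_2^2\le2\|x\|_1^2/(p\xi^2M)$.

The noise vectors at the left vertices are independent. So, with probability tending to $1$, the set $T$ of left vertices whose noise is not good has size at most $2\xi^5M$. By the Cauchy–Schwarz inequality,

$$\sum_{u\in T}x_u\le\sqrt{4\xi^3/p}\;\|x\|_1<\frac\xi2\|x\|_1$$

for small $\xi$. Together with (7), this gives

$$\langle\omega,\lambda\rangle\ge\xi\|x\|_1-2\sum_{u\in T}x_u>0 .$$

Hence the transmitted codeword is the unique optimum. Taking $\xi$ to be a small multiple of $\varepsilon$ finishes the proof. ∎
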